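\documentclass[12pt,oneside,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3.0cm,right=3.0cm,top=2.0cm,bottom=2.0cm]{geometry}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hN}{\widehat N}
\newcommand{\hf}{\hat f}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}

\begin{document}
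\title{Scalar Curvature and Volume in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Schoen's conjecture in every dimension $n\geq3$: on a closed
hyperbolic $n$-manifold, a metric with scalar curvature at least $-n(n-1)$ has
at least the hyperbolic volume, and equality forces the metric to be
hyperbolic. More generally, we obtain a sharp lower bound for the
$L^{n/2}$-norm of the negative part of the scalar curvature of any closed,
oriented manifold, spin or not, which maps with nonzero degree to a closed
manifold of sectional curvature at most $-1$ or to a closed, nonflat Einstein
manifold of nonpositive sectional curvature. This determines the Yamabe
invariant of every closed locally symmetric space of noncompact type and
answers a question of J.~Deng.
\end{abstract}

{\small\noindent\textbf{\textit{Keywords---}} Scalar curvature, Schoen's
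conjecture, Yamabe invariant, locally symmetric spaces, trace norm, Dirac
operators, rigidity.\par}

\tableofcontents

\section{Introduction}

Scalar curvature measures how the volume of a very small ball departs from
its Euclidean value, and a lower bound for it says little about balls of a
fixed size. Schoen \cite{Sch89} nevertheless conjectures that such a bound
controls the total volume of a closed hyperbolic manifold $(M^n,g_H)$: among
the metrics with $\Sc_g\geq-n(n-1)$, the metric $g_H$ should have the least
volume. For $n=3$, this follows from Perelman's work \cite{Per03,And06}.
Besson, Courtois, and Gallot prove it for metrics close to $g_H$ \cite{BCG91}
and under the stronger bound $\Ric_g\geq-(n-1)g$ \cite{BCG95}. The entropy
bound behind the latter result fails for scalar curvature \cite{KSX25,WZ26}.
For $n=4$, Deng \cite[Theorem~A]{Den25} proves the conjecture when $g$ is
self-dual or anti-self-dual, and when the Yamabe metric of $[g]$ is Einstein
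or satisfies a volume comparison for small balls. A recent OpenAI preprint
\cite{OAI26b} bounds the simplicial volume of any closed, oriented manifold by
a dimensional multiple of $\int(\Sc_g^-)^{n/2}\,dv_g$, where
$\Sc_g^-=\max\{0,-\Sc_g\}$. This gives Schoen's inequality up to a dimensional
factor. The sharp inequality has remained open for $n\geq4$; see
\cite[Section~1]{McC26}. We prove it in all dimensions, with no further
assumption on the metric.

\begin{maintheorem}\label{A}
Let $(M^n,g_H)$, $n\geq3$, be a closed, connected hyperbolic manifold. Every
Riemannian metric $g$ on $M$ with $\Sc_g\geq-n(n-1)$ satisfies
$\Vol_g(M)\geq\Vol_{g_H}(M)$, with equality if and only if $g$ is isometric to
$g_H$.
\end{maintheorem}

The inequality is a special case of an integral estimate in which the domain
is arbitrary and the target need not have constant curvature.

\begin{maintheorem}\label{B}
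Let $(N^n,g)$ and $(M^n,h)$, $n\geq3$, be closed, connected, oriented
Riemannian manifolds, and let $f:N\to M$ be a continuous map. Suppose that the
sectional curvature $K_h$ of $h$ satisfies either
\begin{enumerate}
\item[(i)] $K_h\leq-1$, or
\item[(ii)] $K_h\leq0$, with $\Ric_h=-(n-1)h$.
\end{enumerate}
Then
\begin{equation}\label{main}
\int_N\left(\frac{\Sc_g^-}{n(n-1)}\right)^{n/2}dv_g\geq|\deg f|\,\Vol_h(M).
\end{equation}
\end{maintheorem}

In case~(ii), Riemannian coverings give equality. Every closed locally
symmetric space of noncompact type carries a metric as in~(ii), so its Yamabe
invariant is determined (Corollary~\ref{Yamabe}). In dimensions $n\geq4$, the
only cases previously known to us are the K\"ahler ones in dimension~$4$,
which LeBrun \cite{LeB96} treats by Seiberg--Witten theory. Theorem~\ref{B}
also answers Deng's question on maps of nonzero degree to hyperbolic
manifolds, and it yields his Volume Rigidity and Hyperbolic Rigidity
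Conjectures \cite[Section~4]{Den25}.

As in the barycenter method of \cite{BCG95}, we replace $f$ by a map whose
Jacobian can be estimated. For a linear map $A$ between $n$-dimensional
Euclidean spaces, a \emph{singular value decomposition} consists of
orthonormal bases $(e_i)$ and $(v_i)$ with $Ae_i=\lambda_iv_i$,
$\lambda_i\geq0$. The \emph{trace norm} of $A$ is $|A|_1=\sum_i\lambda_i$. If
$A$ takes values in a tangent space of $(M,h)$, we put
\[
K[A]=\sum_{i\neq j}\lambda_i\lambda_jK_h(v_i,v_j).
\]
This is a contraction of the curvature tensor with two copies of
$(AA^*)^{1/2}$, so it does not depend on the bases. Our map need not be
continuous. By a \emph{Lusin map} we mean a map $u$, together with a field
$du$ of linear maps, defined on a countable union of closed sets, on each of
which $u$ and $du$ agree locally with a $C^1$ map and its differential. The
area formula applies to Lusin maps.

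\begin{maintheorem}\label{C}
Let $(N^n,g)$ and $(M^n,h)$, $n\geq3$, be closed, connected, oriented
Riemannian manifolds with $K_h\leq0$, and let $f:N\to M$ have nonzero degree.
For every $\varepsilon>0$, there is a Lusin map $u$ from a subset of $N$ of
full measure to $M$ such that almost every point of $M$ has at least
$|\deg f|$ preimages $x$ at which $du(x)$ is invertible and
\begin{equation}\label{pointwise}
\Sc_g(x)\leq K[du(x)]+\varepsilon.
\end{equation}
\end{maintheorem}

Theorem~\ref{B} follows from Theorem~\ref{C} by the arithmetic--geometric mean
inequality and the area formula. The proof of Theorem~\ref{C} has three steps.
First, we obtain $u$ as the limit of a minimizing sequence for
\[
\int_N\Bigl(|du|_1+\frac\kappa2\,\dist(u,f)^2\Bigr)dv_g,
\]
where $\kappa>0$ is small and the distance is measured between lifts. We use
no regularity of $u$ beyond bounded variation. Second, for a point $y$ in the
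universal cover of $M$, we perturb a Dirac operator by the potential
$T\exp_y^{-1}\circ\, u$. The degree forces this operator to have a kernel. Its
Weitzenb\"ock formula contains a negative term of size $T|du|_1$, and the first
variation of the functional controls exactly this term, for all $T$ at once.
Third, we let $T\to\infty$. For almost every $y$, the kernel concentrates on
Gaussians centered at nondegenerate points of $u^{-1}(y)$, and the terms of
order one give \eqref{pointwise}. The twisting curvature of the Clifford bundle
has expectation zero in these Gaussian states, which is why no spin structure
is needed.

Several ingredients come from earlier work. On surfaces, the integral of the
trace norm is the $1$-Schatten energy of \cite{BST17,BMS19}, which is closely
related to the functional of Trapani and Valli \cite{TV95}. For real-valued
$u$, our functional is that of Rudin, Osher, and Fatemi \cite{ROF92}, and the
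level sets of its minimizers are $\mu$-bubbles in the sense of Gromov
\cite{Gro23}. Its zeroth-order term plays a role similar to the regularization
of Jang's equation by Schoen and Yau \cite{SY81}. Ordered families of
$\mu$-bubbles are used, one coordinate at a time, in \cite{OAI26b}. The
localization as $T\to\infty$ is Witten's \cite{Wit82}. The use of
$\exp_y^{-1}$ together with a Dirac operator goes back to Gromov and Lawson
\cite{GL83}, and $\R^n$-valued potentials are applied to scalar curvature by
Wang, Xie, and Yu \cite{WXY24}. To our knowledge, choosing the potential by
minimizing the trace norm is new.

\paragraph*{Organization of the Paper.}
Section~\ref{2} constructs the map $u$. Section~\ref{3} computes the index of
the perturbed Dirac operators and proves two estimates for their kernels.
Section~\ref{4} studies the limit $T\to\infty$ and proves Theorems~\ref{C}
and~\ref{B}. Section~\ref{5} treats the case of equality, completes the proof
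of Theorem~\ref{A}, and gives the applications.

\section{Nonpositive curvature and trace-norm minimizers}\label{2}

Throughout Sections~\ref{2}--\ref{4}, we keep the hypotheses of
Theorem~\ref{C}. We take $f$ smooth, put $m=|\deg f|$ and $L=\max_N|df|_1$, and
fix $\kappa\in(0,1]$ with $2\kappa L\leq\varepsilon$. All constants may depend
on these data.

Let $\pi:H\to M$ be the Riemannian universal cover, with deck group $\Gamma$,
and let
\[
\hN=\{(x,p)\in N\times H: f(x)=\pi(p)\},\qquad \hf(x,p)=p.
\]
Then $\hN\to N$ is a $\Gamma$-covering, possibly disconnected, to which we lift
$g$. The map $\hf:\hN\to H$ is equivariant and proper, and it has the same
degree as $f$. Invariant functions on $\hN$ are regarded as functions on $N$.
An integral with no indicated domain is taken over $\hN$.

For a symmetric bilinear form $Q$ on the target of a linear map $A$, we write
\[
Q[A]=\operatorname{tr}\bigl(Q\,(AA^*)^{1/2}\bigr)=\sum_i\lambda_iQ(v_i,v_i).
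\]
This expression is linear and monotone in $Q$, and $h[A]=|A|_1$. We identify
symmetric forms with self-adjoint endomorphisms, and $|A|$ denotes the
Hilbert--Schmidt norm.

For $y\in H$, let $r_y=\dist(\cdot,y)$, and let
$z_y=\exp_y^{-1}:H\to T_yH\cong\R^n$ be oriented normal coordinates. By the
Cartan--Hadamard and Rauch theorems, $z_y$ is a diffeomorphism and
\begin{equation}\label{comparison}
|z_y|=r_y,\qquad z_y^*g_E\leq h\leq\Hess(r_y^2/2),
\end{equation}
where $g_E$ is the Euclidean metric. In particular,
\[
\omega_y:=\Hess(r_y^2/2)-\tfrac12\,(h+z_y^*g_E)\geq0.
\]
Let $R$ be the curvature tensor at $y$, with $R(v,w,w,v)=K_h(v,w)$ for
orthonormal $v,w$. In the coordinates $z=z_y$, one has
$h=g_E-\frac13R(\cdot,z,z,\cdot)+O(|z|^3)$. The Hessian of $r_y^2/2$ is half
the Lie derivative of $h$ along $\sum z^i\partial_i$, so it equals
$g_E-\frac23R(\cdot,z,z,\cdot)+O(|z|^3)$. Therefore
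\begin{equation}\label{omega}
\omega_y=-\tfrac12R(\cdot,z,z,\cdot)+O(|z|^3).
\end{equation}

Put $q=n+1$. For a continuous equivariant map $w:\hN\to H$ of class
$W^{1,q}_{\mathrm{loc}}$, set $\rho_w=\dist(w,\hf)$ and
\[
E_\delta(w)=\int_N\Bigl(|dw|_1+\frac\kappa2\rho_w^2+\delta|dw|^q\Bigr),
\qquad\delta\geq0.
\]
Since $|d\rho_w|\leq|dw|+|df|$, Morrey's inequality on $N$ gives
\begin{equation}\label{Morrey}
\sup\rho_w\leq C\bigl(1+\|\rho_w\|_{L^2(N)}+\|dw\|_{L^q(N)}\bigr).
\end{equation}
For $\delta>0$, a minimizing sequence therefore has a subsequence which
converges locally uniformly and, in a global chart of $H$, weakly in
$W^{1,q}_{\mathrm{loc}}$. The integrand is continuous, and it is convex in
$dw$, so the limit is a minimizer. Choose $\delta_k\downarrow0$ and minimizers
$u_k$ of $E_{\delta_k}$, and write $\rho_k=\rho_{u_k}$. For every $w$, we have
\[
\inf E_0+\delta_k\int_N|du_k|^q\leq E_{\delta_k}(u_k)\leq E_{\delta_k}(w)
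\longrightarrow E_0(w).
\]
Hence
\begin{equation}\label{bounds}
\sup_k\int_N\bigl(|du_k|_1+\rho_k^2\bigr)<\infty,\qquad
\delta_k\int_N|du_k|^q\longrightarrow0.
\end{equation}
Let $X_k=-\kappa\exp_{u_k}^{-1}\hf$ be the gradient of
$p\mapsto\frac\kappa2\dist(p,\hf)^2$ at $p=u_k$. From now on, minimality is
used only through the following lemma.

\begin{lemma}\label{variation}
Let $\varphi\geq0$ be a smooth function with compact support in an open set
$O\subset\hN$, and let $G(x,p)$ be a smooth function on $O\times H$. Put
$V=\nabla_pG$ and $Q=\Hess_pG$, and let $\partial_xV:T_x\hN\to T_pH$ be the
derivative of $V$ in $x$. Suppose that $Q\geq0$ and that
$|V|+|\partial_xV|_1\leq C(1+\dist(p,\hf(x)))$ for
$x\in\operatorname{supp}\varphi$. Then, as $k\to\infty$,
\[
\int\varphi\bigl(Q[du_k]+\langle X_k,V\rangle\bigr)
\leq\int\bigl(\varphi\,|\partial_xV|_1+|V|\,|d\varphi|\bigr)+o(1),
\]
where $V$, $Q$, and $\partial_xV$ are evaluated at $(x,u_k(x))$.
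\end{lemma}

\begin{proof}
Let $W$, $\bar Q$, and $P$ be the sums of the $\Gamma$-translates of
$\varphi V$, $\varphi Q$, and $\varphi\,\partial_xV+d\varphi\otimes V$,
respectively. These sums are locally finite and equivariant, they are bounded
for each $k$, and $\nabla W=\bar Q\,du_k+P$. Fix $k$, and consider the
competitors $w_t=\exp_{u_k}(-tW)$ for small $t>0$. After parallel transport
along the geodesics $t\mapsto w_t(x)$, the Jacobi equation gives, almost
everywhere,
\[
dw_t=(I-t\bar Q)\,du_k-tP+O(t^2)(1+|du_k|).
\]
A singular value decomposition of $du_k$ and the triangle inequality for the
trace norm give
\[
|(I-t\bar Q)\,du_k|_1\leq\sum_i\lambda_i|v_i-t\bar Qv_i|
=|du_k|_1-t\bar Q[du_k]+O(t^2)|du_k|_1.
\]
Since $\bar Q\geq0$, we also have $|(I-t\bar Q)\,du_k|\leq|du_k|$ for small
$t$. Finally,
$\frac\kappa2\rho_{w_t}^2=\frac\kappa2\rho_k^2-t\langle X_k,W\rangle+O(t^2)$.
Dividing the inequality $E_{\delta_k}(w_t)-E_{\delta_k}(u_k)\geq0$ by $t$ and
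letting $t\to0$, we obtain
\[
\int_N\bigl(\bar Q[du_k]+\langle X_k,W\rangle\bigr)
\leq\int_N|P|_1+q\,\delta_k\int_N|du_k|^{q-1}|P|.
\]
By \eqref{Morrey} and \eqref{bounds}, $\sup|P|\leq C(1+\|du_k\|_{L^q(N)})$ with
$C$ independent of $k$. The last term is thus at most
$C\delta_k(1+\|du_k\|_{L^q(N)}^q)$, which tends to zero. Unfolding the sums
over $\Gamma$ in the other terms gives the lemma.
\end{proof}

The lemma will be applied to sums of functions of the following type. Let
$\ell:O\to H$ be smooth, and let $G=\beta(\dist(p,\ell(x)))$, where
$\beta'(t)=t\,b(t)$ and $b$ is a nonnegative, nondecreasing smooth function of
$t^2$. Then $V=-b(|v|)\,v$ with $v=\exp_p^{-1}\ell(x)$. The derivative of
$v\mapsto b(|v|)\,v$ has eigenvalues $b$ and $\beta''\geq b$, and $\exp_p^{-1}$
is $1$-Lipschitz. Together with \eqref{comparison}, this gives
\begin{equation}\label{test}
Q\geq b\,h,\qquad|\partial_xV|_1\leq\beta''\,|d\ell|_1.
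\end{equation}
The growth condition of Lemma~\ref{variation} holds whenever $\beta''$ is
bounded.

\begin{proposition}\label{limit}
After passing to a subsequence, there is an equivariant Borel map
$u:\hN\to H$ such that $\dist(u_k,u)\to0$ in $L^2(N)$. Moreover,
$\rho:=\dist(u,\hf)$ belongs to $L^n(N)$, and $z_y\circ u$ has locally bounded
variation for every $y\in H$.
\end{proposition}

\begin{proof}
By \eqref{comparison} and \eqref{bounds}, the maps $z_y\circ u_k$ are bounded
in $W^{1,1}_{\mathrm{loc}}$ for each $y$. Hence a subsequence of $(u_k)$
converges almost everywhere to an equivariant map $u$, and each $z_y\circ u$
has locally bounded variation. On the invariant null set where the subsequence
does not converge, put $u=\hf$.

For $a\geq1$, apply Lemma~\ref{variation} with $\ell=\hf$, with
$b(t)=b_a(t)=\bigl(t^2/(1+t^2/a^2)\bigr)^n$, and with a function $\varphi$
whose $\Gamma$-translates sum to $1$. Here $\beta''\leq(2n+1)b_a$, so
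\[
\kappa\int_N\rho_k^2\,b_a(\rho_k)\leq C\int_N(1+\rho_k)\,b_a(\rho_k)+o(1)
\]
with $C$ independent of $a$. Since $b_a(t)\leq t^{2n}$, we have
$C(1+t)b_a(t)\leq\frac\kappa2t^2b_a(t)+C'$ with $C'$ independent of $a$. Thus
$\limsup_k\int_N\rho_k^2\,b_a(\rho_k)$ is bounded independently of $a$. As
$b_a(t)\geq(a^2/2)^n$ for $t\geq a$, the functions $\rho_k^2$ are uniformly
integrable, which gives the convergence in $L^2$. Fatou's lemma, first in $k$
and then in $a$, gives $\rho\in L^{2n+2}(N)$.
\end{proof}

We use two classical properties of a map $w$ of locally bounded variation on
an open subset of $\R^n$ \cite[Sections~6.1.1 and~6.6.2]{EG92}. For almost
every $x$, there is a linear map $dw(x)$ with
\[
\int_{|\zeta|<s}|w(x+\zeta)-w(x)-dw(x)\zeta|\,d\zeta=o(s^{n+1})
\qquad(s\to0).
\]
Moreover, on a compact set, $w$ and $dw$ agree with a $C^1$ map and its
differential outside a set of arbitrarily small measure.

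Call $x\in\hN$ \emph{regular} if there is a linear map
$du(x):T_x\hN\to T_{u(x)}H$ such that
\begin{equation}\label{regular}
\int_{B_s(x)}\dist(u,\ell_x)=o(s^{n+1}),\qquad\text{where }\ 
\ell_x(\exp_x\zeta)=\exp_{u(x)}(du(x)\zeta),
\end{equation}
and if the measurable field $du$ so defined is approximately continuous at
$x$. Since $|z_y|=r_y$, we have $\dist(p,p')\leq C|z_y(p)-z_y(p')|$ for all
$p\in H$ when $p'$ stays in a compact set. The first property, applied to
$z_y\circ u$, therefore shows that almost every point is regular. Apply the
second property on lifts of finitely many coordinate balls covering $N$, with
open exceptional sets of total measure at most $2^{-i}$, and remove all those
with $i>j$. This gives closed invariant sets
$\Lambda_1\subset\Lambda_2\subset\cdots$ of regular points such that
\begin{equation}\label{Lusin}
\Vol_g\bigl((\hN\setminus\Lambda_j)/\Gamma\bigr)\leq2^{-j},
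\end{equation}
and such that, on each $\Lambda_j$, the map $u$ and the field $du$ agree
locally with a $C^1$ map and its differential. Put
$\Lambda=\bigcup_j\Lambda_j$. The Lusin map of Theorem~\ref{C} will be the map
$\Lambda/\Gamma\to M$ induced by $u$.

For a nonnegative form $\omega$, the function $A\mapsto\omega[A]$ need not be
convex. Its integral is nevertheless lower semicontinuous along our sequence.

\begin{proposition}\label{lsc}
Let $\omega\geq0$ be a continuous symmetric $2$-tensor on $H$, and let
$\varphi\geq0$ be continuous with compact support in $\hN$. Then
\[
\liminf_{k\to\infty}\int\varphi\,\omega[du_k]\geq\int\varphi\,\omega[du].
\]
\end{proposition}

\begin{proof}
By monotone convergence, we may assume that $\omega$ has compact support. Pass
to a subsequence which realizes the lower limit and along which the measures
$|du_k|_1\,dv_g$ and $\omega[du_k]\,dv_g$ converge weakly to Radon measures
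$\mu$ and $\mu_\omega$. Let $x$ be a regular point at which these measures have
finite densities $\theta$ and $\theta_\omega$ with respect to $dv_g$, and put
$A=du(x)$. Almost every point has these properties, so it suffices to prove
$\theta_\omega\geq\omega[A]$.

Fix a smooth, radially nonincreasing function $\varphi_1\geq0$ on $T_x\hN$ of
integral $1$, supported in the unit ball, and put
$\varphi_s(\exp_x\zeta)=s^{-n}\varphi_1(\zeta/s)$ for small $s$. Then
$\int\varphi_s\,d\mu\to\theta$ and $\int\varphi_s\,d\mu_\omega\to\theta_\omega$
as $s\to0$.

We first bound $\theta$. Apply Lemma~\ref{variation} with $\varphi_s$ and
$G=\frac12\dist(p,\ell_x)^2$. The number $-\langle X_k,V\rangle$ is the initial
derivative of the convex function $\frac\kappa2\dist(\cdot,\hf)^2$ along the
geodesic $[0,1]\to H$ from $u_k$ to $\ell_x$. It is at most the final
derivative, hence at most $\kappa\,\dist(\ell_x,\hf)\,\dist(u_k,\ell_x)$. Using
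\eqref{test} and letting $k\to\infty$, we get
\[
\int\varphi_s\,d\mu\leq\int\varphi_s|d\ell_x|_1
+\int\dist(u,\ell_x)\bigl(|d\varphi_s|+C\varphi_s\bigr).
\]
By \eqref{regular}, the last integral tends to zero with $s$. Hence
\begin{equation}\label{density}
\theta\leq|A|_1.
\end{equation}

Now write $z=z_{u(x)}$ and $r=r_{u(x)}$, and let $\omega_0$ be the value of
$\omega$ at $u(x)$, regarded as a constant form on $\R^n$. Given
$\eta\in(0,1)$, choose a smooth function $\chi:[0,\infty)\to[0,1]$ which equals
$1$ near $0$ and satisfies $-\eta\leq t\chi'(t)\leq0$. Take its support so
small that $\omega\geq z^*\omega_0-\eta h$ wherever $\chi(r)\neq0$. Put
$\Theta=\chi(r)z:H\to\R^n$. For a unit vector $v\in TH$, the vector
$v'=d\Theta(v)$ satisfies $|v'|\leq1$ and $|v'-\chi\,dz(v)|\leq\eta$. Hence
\[
\omega(v,v)\geq\chi^2\omega(v,v)\geq\omega_0(v',v')-C\eta,
\]
where $C$ depends only on $\omega_0$. For a unit vector $e'\in\R^n$, we have
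$|v'-e'|^2\leq2(1-\langle v',e'\rangle)$ and
$\omega_0(v',v')\geq\omega_0(v',e')-|\omega_0|\,|v'-e'|$. Young's inequality
then gives
\begin{equation}\label{affine}
\omega(v,v)\geq\omega_0(v',e')-C\eta-C_\eta\bigl(1-\langle v',e'\rangle\bigr).
\end{equation}

Let $U:T\hN\to\R^n$ be a smooth field of linear isometries near $x$ with
$A=(AA^*)^{1/2}U(x)$. At a point near $x$, take a singular value decomposition
of $du_k$ and apply \eqref{affine} with $v=v_i$ and $e'=Ue_i$. Multiplying by
$\lambda_i$ and summing yields
\[
\omega[du_k]\geq\langle d(\Theta\circ u_k),\omega_0U\rangle-C\eta|du_k|_1
-C_\eta\bigl(|du_k|_1-\langle d(\Theta\circ u_k),U\rangle\bigr).
\]
For any smooth field $\Xi$ of linear maps $T\hN\to\R^n$, integration by parts
and \eqref{regular} show that
\[
\lim_{s\to0}\lim_{k\to\infty}\int\varphi_s\langle d(\Theta\circ u_k),\Xi\rangle
=\lim_{s\to0}\int\varphi_s\langle d(\Theta\circ\ell_x),\Xi\rangle
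=\langle A,\Xi(x)\rangle.
\]
Since $\langle A,\omega_0U(x)\rangle=\omega[A]$ and
$\langle A,U(x)\rangle=|A|_1$, we conclude that
\[
\theta_\omega\geq\omega[A]-C\eta\theta-C_\eta(\theta-|A|_1)
\geq\omega[A]-C\eta\theta,
\]
where the last step is \eqref{density}. Let $\eta\to0$.
\end{proof}

\section{Dirac operators with measurable potentials}\label{3}

Let $\cS$ be the bundle of complexified Clifford algebras of
$T\hN\oplus\R^n$, with the convention $e^2=-|e|^2$. It is a Hermitian bundle of
rank $4^n$, with the connection induced by the Levi-Civita connection and the
trivial connection on $\R^n$. For $e\in T\hN$, let $c(e)$ be left
multiplication by $e$. For $v\in\R^n$, let $\bar c(v)$ be left multiplication
by $\sqrt{-1}\,v$. Then $c(e)$ is skew-adjoint, $\bar c(v)$ is self-adjoint,
$\bar c(v)^2=|v|^2$, and $c(e)$ anticommutes with $\bar c(v)$. Let $\tau$ be
left multiplication by $(\sqrt{-1})^n$ times the oriented volume element of
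$T\hN\oplus\R^n$. It is a parallel self-adjoint involution which anticommutes
with $c(e)$ and $\bar c(v)$. We call its eigenbundles \emph{even} and
\emph{odd}.

The Dirac operator $\cD=\sum_ic(e_i)\nabla_{e_i}$ satisfies the Lichnerowicz
formula for Clifford modules \cite[Theorem~3.52]{BGV92},
\[
\cD^2=\nabla^*\nabla+\frac{\Sc_g}4+\cR,\qquad
\cR=\sum_{i<j}c(e_i)c(e_j)F(e_i,e_j).
\]
Here the twisting curvature $F(e_i,e_j)$ is a right multiplication, so it
commutes with all $c(e)$ and $\bar c(v)$. For
$\Phi\in W^{1,q}_{\mathrm{loc}}(\hN,\R^n)$, we have
$\cD\,\bar c(\Phi)+\bar c(\Phi)\,\cD=\sum_ic(e_i)\bar c(d\Phi(e_i))$. A
singular value decomposition shows that this endomorphism has operator norm at
most $|d\Phi|_1$. Thus, for $\psi\in C_c^\infty(\cS)$,
\begin{equation}\label{Weitzenbock}
\|(\cD+\bar c(\Phi))\psi\|^2\geq\int\Bigl(|\nabla\psi|^2
+\Bigl(|\Phi|^2-|d\Phi|_1+\frac{\Sc_g}4\Bigr)|\psi|^2
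+\langle\cR\psi,\psi\rangle\Bigr),
\end{equation}
where $\|\cdot\|$ is the $L^2$-norm on $\hN$.

The local model is the harmonic oscillator. Let $A:T_x\hN\to\R^n$ be
invertible, with singular value decomposition $Ae_i=\lambda_iv_i$. On
$\cS_x$-valued functions of $\zeta=\sum\zeta_ie_i\in T_x\hN$, consider
$\mathcal B_A=\sum_ic(e_i)\partial_{\zeta_i}+\bar c(A\zeta)$. Put
\[
\sigma_i=c(e_i)\bar c(v_i),\qquad
\cS_A=\bigcap_i\ker(\sigma_i+1),\qquad
\xi_A(\zeta)=\prod_i(\lambda_i/\pi)^{1/4}e^{-\lambda_i\zeta_i^2/2}.
\]

\begin{lemma}\label{model}
The $L^2$-kernel of $\mathcal B_A$ is $\xi_A\cS_A$, and
$\mathcal B_A^2\geq2\min_i\lambda_i$ on its orthogonal complement. The space
$\cS_A$ has dimension $2^n$, and $\tau$ acts on it by
$\pm\operatorname{sign}\det A$, where the sign $\pm$ depends only on $n$.
Moreover, $\langle\cR a,a\rangle=0$ for every $a\in\cS_A$.
\end{lemma}

\begin{proof}
The $\sigma_i$ are commuting self-adjoint involutions, and
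\[
\mathcal B_A^2=\sum_i\bigl(-\partial_{\zeta_i}^2+\lambda_i^2\zeta_i^2
+\lambda_i\sigma_i\bigr).
\]
The spectrum of the one-dimensional oscillator gives the first assertion. The
operator $c(e_i)$ anticommutes with $\sigma_i$ and commutes with $\sigma_j$ for
$j\neq i$. Hence the $2^n$ joint eigenspaces of the $\sigma_i$ all have
dimension $4^n/2^n$. Reordering the factors gives
$\sigma_1\cdots\sigma_n=\pm(\operatorname{sign}\det A)\,\tau$. Finally, if
$a\in\cS_A$ and $i\neq j$, then $c(e_i)c(e_j)F(e_i,e_j)a$ lies in
$\ker(\sigma_i-1)$ and is therefore orthogonal to $a$.
\end{proof}

Fix a regular value $y\in H$ of $\hf$, and write $r=r_y$, $z=z_y$, and
$\omega=\omega_y$. Let $\cH$ be the Hilbert space of sections
$\psi\in W^{1,2}(\cS)$ with $r(\hf)\,\psi\in L^2$. It contains
$C_c^\infty(\cS)$ as a dense subspace. It embeds compactly in $L^2$, because
$\hf$ is proper. For $T\geq1$, define
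\[
B_T=\cD+T\,\bar c(z\circ u).
\]

\begin{proposition}\label{index}
The operator $B_T:\cH\to L^2(\cS)$ is bounded, and $\dim\ker B_T\geq2^nm$.
\end{proposition}

\begin{proof}
We begin with the smooth operator $B_T^0=\cD+T\bar c(z\circ\hf)$. It is
essentially self-adjoint on $C_c^\infty(\cS)$, since $\hN$ is complete
\cite{Che73}. By \eqref{Weitzenbock} and the bound $|d(z\circ\hf)|_1\leq L$,
its graph norm is equivalent to the norm of $\cH$. Hence it is self-adjoint on
$\cH$ and has compact resolvent. Its restriction to even sections is Fredholm,
with index independent of $T$, and its restriction to odd sections has the
opposite index.

We compute the index by Witten's localization \cite{Wit82}. Let
$x_1,\dots,x_l$ be the zeros of $z\circ\hf$, and let $A_i$ be its differential
at $x_i$. Compactly supported deformations of the metric and of $z\circ\hf$ do
not change the index. For this computation, we may therefore assume that the
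metric is flat and $z\circ\hf$ is linear on disjoint balls about the $x_i$,
without creating new zeros. Choose smooth functions with
$\chi_0^2+\dots+\chi_l^2=1$ such that, for $i\geq1$, $\chi_i$ is supported in
the $i$-th ball and equals $1$ near $x_i$. Let
$\mathcal V=\bigoplus_{i\geq1}\chi_i\,\xi_{TA_i}\cS_{A_i}$. As $T\to\infty$, we
have $\|B_T^0\psi\|=o(1)\|\psi\|$ on $\mathcal V$. If $\psi\perp\mathcal V$ and
$T$ is large, then $\|B_T^0(\chi_i\psi)\|^2\geq C^{-1}T\|\chi_i\psi\|^2$. This
follows from \eqref{Weitzenbock} for $i=0$ and from Lemma~\ref{model} for
$i\geq1$. Since
$\sum_i\|B_T^0(\chi_i\psi)\|^2\leq\|B_T^0\psi\|^2+C\|\psi\|^2$, we get
$\|B_T^0\psi\|^2\geq2\|\psi\|^2$ for such $\psi$. By the min--max principle in
each parity, the sum of the eigenspaces of $(B_T^0)^2$ with eigenvalue at most
$1$ has the same even and odd dimensions as $\mathcal V$. The index is the
difference of these dimensions, namely
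$\pm2^n\sum_i\operatorname{sign}\det A_i=\pm2^nm$.

The difference $B_T-B_T^0$ is an endomorphism which reverses parity and has
pointwise norm at most $T\rho$. Its part supported on $\{\rho\leq a\}$ is
bounded on $L^2$, hence compact as a map $\cH\to L^2$. For the remaining part,
apply the H\"older and Sobolev inequalities on the lifts of finitely many
coordinate balls covering $N$ and sum. This gives
\[
\|\rho\,1_{\{\rho>a\}}\psi\|\leq
C\,\|\rho\,1_{\{\rho>a\}}\|_{L^n(N)}\,\|\psi\|_{W^{1,2}}.
\]
By Proposition~\ref{limit}, the coefficient tends to zero as $a\to\infty$.
Hence $B_T-B_T^0:\cH\to L^2$ is compact. The restriction of $B_T$ to one of the
two parities is therefore Fredholm of index $2^nm$.
\end{proof}

The next proposition is the central step. Its first estimate will localize the
kernel of $B_T$, and its second carries the sharp constant.

\begin{proposition}\label{estimates}
There is a constant $C_1$, independent of $T\geq1$, such that every
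$\psi\in\ker B_T$ satisfies
\begin{equation}\label{energy}
\int\bigl(|\nabla\psi|^2+T^2r(u)^2|\psi|^2\bigr)\leq C_1T\,\|\psi\|^2
\end{equation}
and
\begin{equation}\label{sharp}
\int\Bigl(\Bigl(\frac{\Sc_g}4-\frac{\kappa L}2+T\,\omega[du]\Bigr)|\psi|^2
+\langle\cR\psi,\psi\rangle\Bigr)\leq0.
\end{equation}
\end{proposition}

\begin{proof}
Fix $T$, and first let $\psi\in C_c^\infty(\cS)$ be arbitrary. Put
\[
B_{T,k}=\cD+T\bar c(z\circ u_k),\qquad
J_k=\int\bigl(|\nabla\psi|^2+T^2r(u_k)^2|\psi|^2\bigr).
\]
By Proposition~\ref{limit}, $B_{T,k}\psi\to B_T\psi$ in $L^2$, and $J_k$
converges to the left side $J$ of \eqref{energy}.

Apply Lemma~\ref{variation} with
\[
\varphi=|\psi|^2,\qquad
G(x,p)=\frac T2\,r(p)^2+\frac\kappa4\,\dist(p,\hf(x))^2.
\]
Then $V=Tr\nabla r+\frac12X_k$. By \eqref{test}, we have
$Q\geq T\,\Hess(r^2/2)+\frac\kappa2h$ and $|\partial_xV|_1\leq\kappa L/2$.
Furthermore,
\[
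|V|\,|d\varphi|\leq|\nabla\psi|^2+|V|^2|\psi|^2,\qquad
|V|^2-\langle X_k,V\rangle=T^2r^2-\tfrac14|X_k|^2\leq T^2r^2.
\]
The lemma therefore gives
\begin{equation}\label{Hardy}
\int\Bigl(T\,\Hess(r^2/2)[du_k]+\frac\kappa2|du_k|_1\Bigr)|\psi|^2
\leq J_k+\frac{\kappa L}2\|\psi\|^2+o(1).
\end{equation}
On the other hand, a singular value decomposition of $du_k$ gives
\[
|d(z\circ u_k)|_1\leq\sum_i\lambda_i|dz(v_i)|
\leq\sum_i\lambda_i\,\frac{1+|dz(v_i)|^2}2=\tfrac12(h+z^*g_E)[du_k].
\]
Hence \eqref{Weitzenbock} implies
\begin{equation}\label{Bochner}
\|B_{T,k}\psi\|^2\geq J_k-\frac T2\int(h+z^*g_E)[du_k]\,|\psi|^2
+\int\Bigl(\frac{\Sc_g}4|\psi|^2+\langle\cR\psi,\psi\rangle\Bigr).
\end{equation}

Insert the lower bound \eqref{Hardy} for $J_k$ into \eqref{Bochner}, discard
the term $\frac\kappa2|du_k|_1$, and let $k\to\infty$. By the definition of
$\omega$ and Proposition~\ref{lsc},
\begin{equation}\label{sharp form}
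\|B_T\psi\|^2\geq\int\Bigl(\Bigl(\frac{\Sc_g}4-\frac{\kappa L}2
+T\,\omega[du]\Bigr)|\psi|^2+\langle\cR\psi,\psi\rangle\Bigr).
\end{equation}
Alternatively, put $I_k=\int|du_k|_1|\psi|^2$. By \eqref{comparison}, the
inequalities \eqref{Hardy} and \eqref{Bochner} imply
\[
\Bigl(T+\frac\kappa2\Bigr)I_k\leq J_k+C\|\psi\|^2+o(1),\qquad
\|B_{T,k}\psi\|^2\geq J_k-TI_k-C\|\psi\|^2,
\]
with $C$ independent of $T$. Eliminating $I_k$ and letting $k\to\infty$ gives
\begin{equation}\label{energy form}
\|B_T\psi\|^2\geq\frac\kappa{2T+\kappa}\,J-2C\|\psi\|^2.
\end{equation}
Since $B_T:\cH\to L^2$ is bounded and $\omega[du]\geq0$, the inequalities
\eqref{sharp form} and \eqref{energy form} extend to all $\psi\in\cH$ by
density and Fatou's lemma. For $\psi\in\ker B_T$, they give \eqref{sharp} and
\eqref{energy}, with $C_1=6C/\kappa$.
\end{proof}

\section{Negative scalar curvature and volume}\label{4}

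For $y\in H$, put
\[
\vartheta_j(y)=\limsup_{s\to0}s^{-n}\,
\Vol_g\{x\in\hN\setminus\Lambda_j: r_y(u(x))\leq s\}.
\]
We call $y$ \emph{generic} if it is a regular value of $\hf$, if $du$ is
invertible at every point of $\Lambda\cap u^{-1}(y)$, and if
$\vartheta_j(y)\to0$ as $j\to\infty$.

\begin{lemma}\label{generic}
Almost every $y\in H$ is generic.
\end{lemma}

\begin{proof}
The first two conditions hold almost everywhere by Sard's theorem for $C^1$
maps between manifolds of equal dimension. The push-forward of
$dv_g|_{\hN\setminus\Lambda_j}$ by $u$ is the lift of a measure on $M$ of total
mass at most $2^{-j}$, by \eqref{Lusin}. Almost everywhere, $\vartheta_j$ is a
dimensional multiple of the density of its absolutely continuous part. Hence
$\int_M\sum_j\vartheta_j<\infty$, which gives the third condition.
\end{proof}

Fix a generic $y$, and put $Z_j=\Lambda_j\cap u^{-1}(y)$ and $Z=\bigcup_jZ_j$.
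On $\Lambda_j$, the map $u$ is continuous and $\rho$ is bounded, so
$u|_{\Lambda_j}$ is proper. By the inverse function theorem, $Z_j$ is finite,
and there is a constant $C_j'$ such that, for all sufficiently small $s$,
\begin{equation}\label{fiber}
\Lambda_j\cap\{r(u)\leq s\}\subset\bigcup_{x\in Z_j}B_{C_j's}(x).
\end{equation}
For $x\in Z$, regard $du(x)$ as a map to $T_yH\cong\R^n$, and trivialize $\cS$
near $x$ by parallel transport along radial geodesics. For a section $\psi_T$,
define its rescaling at $x$ by
\[
\Psi_{T,x}(\zeta)=T^{-n/4}\,\psi_T\bigl(\exp_x(\zeta/\sqrt T)\bigr),
\qquad\zeta\in T_x\hN.
\]

\begin{proposition}\label{concentration}
Let $\psi_T\in\ker B_T$ satisfy $\|\psi_T\|=1$, for $T=1,2,\dots$. There are
vectors $a_x\in\cS_{du(x)}$, $x\in Z$, such that, along a subsequence,
$\Psi_{T,x}\to\xi_{du(x)}a_x$ in $L^2_{\mathrm{loc}}$ for every $x\in Z$.
Moreover,
\begin{equation}\label{mass}
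\sum_{x\in Z}|a_x|^2=1
\end{equation}
and
\begin{equation}\label{sum}
\sum_{x\in Z}|a_x|^2\bigl(\Sc_g(x)-K[du(x)]-2\kappa L\bigr)\leq0.
\end{equation}
\end{proposition}

\begin{proof}
Let $x\in Z$ and $A=du(x)$. By \eqref{regular}, the rescaled potentials
\[
\Phi_T(\zeta)=\sqrt T\,z\bigl(u(\exp_x(\zeta/\sqrt T))\bigr)
\]
converge to $A\zeta$ in $L^1_{\mathrm{loc}}$. By \eqref{energy}, the sections
$\Psi_{T,x}$ are bounded in $W^{1,2}_{\mathrm{loc}}$, and the products
$\bar c(\Phi_T)\Psi_{T,x}$ are bounded in $L^2_{\mathrm{loc}}$. Along a
subsequence, $\Psi_{T,x}$ converges to some $\Psi\in L^2$, weakly in
$W^{1,2}_{\mathrm{loc}}$ and strongly in $L^2_{\mathrm{loc}}$. The products
converge to $\bar c(A\zeta)\Psi$ locally in measure, hence weakly in
$L^2_{\mathrm{loc}}$. The rescaled equation $T^{-1/2}B_T\psi_T=0$ therefore
gives $\mathcal B_A\Psi=0$ in the limit. By Lemma~\ref{model},
$\Psi=\xi_Aa_x$ with $a_x\in\cS_A$. Since $Z$ is countable, a diagonal
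subsequence works for all $x$. As $\int\xi_A^2=1$ and distinct points have
disjoint neighborhoods, $\sum_x|a_x|^2\leq1$.

We next show that no mass is lost. Fix $j$ and $t>0$, and split $\hN$ into three
sets. By \eqref{energy},
\[
\int_{\{r(u)>t/\sqrt T\}}|\psi_T|^2\leq\frac{C_1}{t^2}.
\]
Let $E_T=\{r(u)\leq t/\sqrt T\}\setminus\Lambda_j$. Its volume is at most
$(\vartheta_j(y)+o(1))\,t^nT^{-n/2}$. H\"older's inequality, the Sobolev
inequality on $\hN$, and \eqref{energy} give
\[
\int_{E_T}|\psi_T|^2\leq C\,\Vol_g(E_T)^{2/n}\,\|\psi_T\|_{W^{1,2}}^2
\leq C(C_1+1)\,t^2\bigl(\vartheta_j(y)+o(1)\bigr)^{2/n}.
\]
By \eqref{fiber}, the rest of $\hN$ lies in the balls of radius
$C_j't/\sqrt T$ about the points of $Z_j$. The mass of $\psi_T$ in these balls
tends to a limit which is at most $\sum_{x\in Z_j}|a_x|^2$. Consequently,
\[
1\leq\sum_{x\in Z}|a_x|^2+\frac{C_1}{t^2}+C(C_1+1)\,t^2\,\vartheta_j(y)^{2/n}.
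\]
Letting $j\to\infty$ and then $t\to\infty$ proves \eqref{mass}.

It remains to pass to the limit in \eqref{sharp}. The fields $\Sc_g$ and $\cR$
are bounded and continuous. By \eqref{mass} and the last assertion of
Lemma~\ref{model},
\begin{equation}\label{first limit}
\int\Bigl(\Bigl(\frac{\Sc_g}4-\frac{\kappa L}2\Bigr)|\psi_T|^2
+\langle\cR\psi_T,\psi_T\rangle\Bigr)
\longrightarrow\frac14\sum_{x\in Z}|a_x|^2\bigl(\Sc_g(x)-2\kappa L\bigr).
\end{equation}
Let $x\in Z$, and take a singular value decomposition of $A=du(x)$. By
\eqref{omega}, the convergence of $\Phi_T$, and the approximate continuity of
$du$ at $x$,
\[
T\,\omega[du]\bigl(\exp_x(\zeta/\sqrt T)\bigr)\longrightarrow
-\frac12\sum_i\lambda_i\,R(v_i,A\zeta,A\zeta,v_i)
\]
locally in measure. We have $A\zeta=\sum_j\lambda_j\zeta_jv_j$ and
$\int\zeta_j\zeta_l\,\xi_A^2\,d\zeta=\delta_{jl}/(2\lambda_j)$. The integral of
the limit against $\xi_A^2\,d\zeta$ is therefore
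\[
-\frac12\sum_{i\neq j}\lambda_i\,\frac{\lambda_j}2\,K_h(v_i,v_j)=-\frac14K[A].
\]
Since $\omega[du]\geq0$, Fatou's lemma, applied near finitely many points of
$Z$ at a time, gives
\[
\liminf_{T\to\infty}\int T\,\omega[du]\,|\psi_T|^2
\geq-\frac14\sum_{x\in Z}|a_x|^2K[du(x)].
\]
Together with \eqref{sharp} and \eqref{first limit}, this proves \eqref{sum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $y$ be generic, and let $Z'$ be the set of $x\in Z$ with
$\Sc_g(x)\leq K[du(x)]+2\kappa L$. Suppose that $Z'$ has fewer than $m$
elements. The conditions
\[
\int_{|\zeta|<1}\langle\Psi_{T,x},a\rangle\,d\zeta=0
\qquad(x\in Z',\ a\in\cS_{du(x)})
\]
amount to fewer than $2^nm$ linear equations. By Proposition~\ref{index}, they
are satisfied by some $\psi_T\in\ker B_T$ with $\|\psi_T\|=1$, for every $T$.
In Proposition~\ref{concentration}, they force $a_x=0$ for $x\in Z'$. Every term
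of \eqref{sum} is then nonnegative, and at least one is positive by
\eqref{mass}. This contradiction shows that $Z'$ has at least $m$ elements.

Since $\Gamma$ acts freely on $H$ and $u$ is equivariant, distinct points of
$Z'$ have distinct images in $N$. These images are preimages of $\pi(y)$ under
the induced Lusin map $\Lambda/\Gamma\to M$. They satisfy \eqref{pointwise}
because $2\kappa L\leq\varepsilon$. Lemma~\ref{generic} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We may assume that $\deg f\neq0$. We claim that every invertible linear map
$A:T_xN\to T_pM$ satisfies
\begin{equation}\label{AMGM}
-K[A]\geq n(n-1)\,|\det A|^{2/n}.
\end{equation}
In case~(i), we have $-K[A]\geq\sum_{i\neq j}\lambda_i\lambda_j$, and the
arithmetic--geometric mean inequality gives \eqref{AMGM}. In case~(ii), the
weights $w_{ij}=-K_h(v_i,v_j)/(n(n-1))$, $i\neq j$, are symmetric and
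nonnegative, and the Einstein condition gives $\sum_{j\neq i}w_{ij}=1/n$ for
each $i$. Hence
\[
\sum_{i\neq j}w_{ij}\lambda_i\lambda_j\geq\prod_{i\neq j}(\lambda_i\lambda_j)^{w_{ij}}
=\prod_i\lambda_i^{2/n},
\]
which is again \eqref{AMGM}.

Let $u$ be given by Theorem~\ref{C}, and let $N'\subset N$ be the set where $du$
is invertible and \eqref{pointwise} holds. On $N'$, we have
$n(n-1)|\det du|^{2/n}\leq\Sc_g^-+\varepsilon$. The area formula gives
\[
|\deg f|\,\Vol_h(M)\leq\int_{N'}|\det du|\,dv_g
\leq\int_N\left(\frac{\Sc_g^-+\varepsilon}{n(n-1)}\right)^{n/2}dv_g.
\]
Letting $\varepsilon\to0$ proves \eqref{main}.
\end{proof}

\begin{remark}
The following computation is not used in the proofs, but it explains
\eqref{pointwise} without Dirac operators. Suppose that $u$ is a smooth critical
point of $\int|du|_1$ with invertible differential, and let $U$ be the isometric
factor in the polar decomposition of $du$. The Euler--Lagrange equation is
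$\operatorname{div}U=0$. Taking the divergence of $U^*U=I$ twice gives
\[
\Sc_g-K[du]=-\sum_{i,j}\bigl\langle(\nabla_{e_i}U)e_j,(\nabla_{e_j}U)e_i\bigr\rangle.
\]
With $u_{lij}=\langle\nabla du(e_i,e_j),v_l\rangle$, one has
$\langle(\nabla_{e_j}U)e_i,v_l\rangle=(u_{lij}-u_{ilj})/(\lambda_i+\lambda_l)$.
In the sum over $i,j,l$, the terms with $i=j$ are squares, and those with
$l\in\{i,j\}$ vanish. The terms with three distinct indices, say $1,2,3$, add up
to
\[
2\,\frac{\lambda_1(u_{213}-u_{312})^2+\lambda_2(u_{123}-u_{312})^2
+\lambda_3(u_{123}-u_{213})^2}
{(\lambda_1+\lambda_2)(\lambda_1+\lambda_3)(\lambda_2+\lambda_3)}.
\]
Thus $\Sc_g\leq K[du]$. The operators $B_T$ replace the smoothness and the
degree of the minimizer, neither of which is available to us.
\end{remark}

\begin{remark}
Theorem~\ref{C} implies that a closed, oriented manifold which maps with nonzero
degree to a closed manifold of nonpositive curvature, such as a torus, has no
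metric of positive scalar curvature. This qualitative statement is not new; see
\cite{GL83} for spin manifolds, \cite{SY17} for maps to tori, and \cite{OAI26a}
for the general case.
\end{remark}

\section{Rigidity theorems and the Yamabe invariant}\label{5}

We use the following form of the theorem of Besson, Courtois, and Gallot
\cite{BCG95}. Let $f:(N^n,g)\to(M^n,g_H)$, $n\geq3$, be a map of nonzero degree
between closed, connected, oriented manifolds, with $g_H$ hyperbolic. Then the
volume entropy of $g$ satisfies
\begin{equation}\label{BCG}
\mathrm{Ent}(N,g)^n\,\Vol_g(N)\geq|\deg f|\,(n-1)^n\,\Vol_{g_H}(M).
\end{equation}
If equality holds, then, after a rescaling of $g$, the map $f$ is homotopic to a
Riemannian covering.

\begin{theorem}\label{rigidity}
Under the hypotheses of Theorem~\ref{B}, suppose that $\Sc_g\geq-n(n-1)$. Then
$\Vol_g(N)\geq|\deg f|\,\Vol_h(M)$, and equality implies $\Ric_g=-(n-1)g$. When
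$h$ is hyperbolic, equality holds if and only if $f$ is homotopic to a
Riemannian covering.
\end{theorem}

\begin{proof}
Let $\mathcal F(g)$ be the left side of \eqref{main}. Then
$\Vol_g(N)\geq\mathcal F(g)\geq|\deg f|\,\Vol_h(M)$. If equality holds
throughout, then $\Sc_g\equiv-n(n-1)$, and Theorem~\ref{B} shows that $g$
minimizes $\mathcal F$ among all metrics on $N$. The first variation of
$\mathcal F$ at $g$ in the direction of a symmetric $2$-tensor $k$ is
\[
\frac1{2(n-1)}\int_N\langle\Ric_g+(n-1)g,k\rangle\,dv_g.
\]
Hence $\Ric_g=-(n-1)g$, and the Bishop--Gromov inequality gives
$\mathrm{Ent}(N,g)\leq n-1$. When $h$ is hyperbolic, \eqref{BCG} is therefore an
equality, and the equality of volumes shows that no rescaling is needed. The
converse is immediate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Apply Theorem~\ref{rigidity} to the identity map of $M$, or of its orientation
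double cover if $M$ is not orientable. This gives the inequality. In the case of
equality, $g$ has constant sectional curvature $-1$, so it is isometric to $g_H$
by Mostow rigidity.
\end{proof}

The equality case of Theorem~\ref{A} contains the Volume Rigidity Conjecture of
\cite[Section~4]{Den25}, and Theorem~\ref{rigidity} answers the question on maps
of nonzero degree raised there. We turn to the Yamabe invariant $Y(N)$, the
supremum of the Yamabe constants of all conformal classes on $N$.

\begin{corollary}\label{Yamabe}
Under the hypotheses of Theorem~\ref{B}, if $\deg f\neq0$, then
\[
Y(N)\leq-n(n-1)\bigl(|\deg f|\,\Vol_h(M)\bigr)^{2/n}.
\]
Every closed, connected manifold $(M^n,h)$, $n\geq3$, with $K_h\leq0$ and
$\Ric_h=-(n-1)h$ satisfies
\[
Y(M)=-n(n-1)\,\Vol_h(M)^{2/n}.
\]
This applies to every closed locally symmetric space of noncompact type and
dimension at least $3$, with a suitable multiple of the metric defined by the
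Killing form.
\end{corollary}

\begin{proof}
By the solution of the Yamabe problem, each conformal class on $N$ contains a
metric $g$ of constant scalar curvature for which $\Sc_g\Vol_g(N)^{2/n}$ is the
Yamabe constant. By \eqref{main}, this number is negative and satisfies the
stated bound. For the second assertion, take $f=\mathrm{id}$; in this case
\eqref{main} also holds for nonorientable $M$, by passing to the double cover.
The resulting bound is attained by $[h]$, because a metric of constant negative
scalar curvature realizes the Yamabe constant of its conformal class.
\end{proof}

For hyperbolic $h$, the next statement is the Hyperbolic Rigidity Conjecture of
\cite[Section~4]{Den25}.

\begin{corollary}
Under the hypotheses of Theorem~\ref{B}, suppose that $\Sc_g\geq-n(n-1)$ and
that $f$ is smooth with $f^*h\geq g$. Then $f$ is a Riemannian covering.
\end{corollary}

\begin{proof}
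All singular values of $df$ are at least $1$, so $f$ is a covering and
\[
\Vol_g(N)\leq\int_N|\det df|\,dv_g=|\deg f|\,\Vol_h(M).
\]
Theorem~\ref{rigidity} gives the reverse inequality. Hence all singular values
equal $1$.
\end{proof}

In dimension~$4$, we obtain a curvature inequality whose equality case is also
conjectured in \cite[Section~4]{Den25}. Here $W_g$ is the Weyl tensor,
$\mathring{\Ric}_g$ is the traceless Ricci tensor, and the norms are tensor
norms.

\begin{corollary}
Every metric $g$ on a closed, connected, oriented hyperbolic $4$-manifold
$(M,g_H)$ satisfies
\[
\int_M|W_g|^2\,dv_g\leq2\int_M|\mathring{\Ric}_g|^2\,dv_g.
\]
If equality holds and $\Sc_g$ is constant, then $g$ has constant sectional
curvature.
\end{corollary}

\begin{proof}
Comparing the Gauss--Bonnet--Chern formulas for $g$ and $g_H$ gives
\[
\int_M\bigl(2|\mathring{\Ric}_g|^2-|W_g|^2\bigr)dv_g
=\frac16\int_M\Sc_g^2\,dv_g-24\,\Vol_{g_H}(M).
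\]
The right side is nonnegative by \eqref{main}. If $\Sc_g$ is constant, it is
negative by \eqref{main}, and we may rescale it to $-12$. Equality then means
$\Vol_g(M)=\Vol_{g_H}(M)$, and Theorem~\ref{A} applies.
\end{proof}

For a general target as in case~(ii), Theorem~\ref{rigidity} shows only that an
extremal metric is Einstein. Our argument leaves the following question open.

\begin{question}
Let $(M^n,h)$, $n\geq5$, be a closed, irreducible locally symmetric space of
noncompact type with $\Ric_h=-(n-1)h$. If $\Sc_g\geq-n(n-1)$ and
$\Vol_g(M)=\Vol_h(M)$, must $g$ be isometric to $h$?
\end{question}

\addcontentsline{toc}{section}{\refname}
\begin{thebibliography}{WXY24}

\bibitem[And06]{And06}
M.~T. Anderson.
\newblock Canonical metrics on 3-manifolds and 4-manifolds.
\newblock {\em Asian J. Math.}, 10(1):127--163, 2006.

\bibitem[BCG91]{BCG91}
G.~Besson, G.~Courtois, and S.~Gallot.
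\newblock Volume et entropie minimale des espaces localement sym\'etriques.
\newblock {\em Invent. Math.}, 103(2):417--445, 1991.

\bibitem[BCG95]{BCG95}
G.~Besson, G.~Courtois, and S.~Gallot.
\newblock Entropies et rigidit\'es des espaces localement sym\'etriques de
  courbure strictement n\'egative.
\newblock {\em Geom. Funct. Anal.}, 5(5):731--799, 1995.

\bibitem[BGV92]{BGV92}
N.~Berline, E.~Getzler, and M.~Vergne.
\newblock {\em Heat kernels and Dirac operators}.
\newblock Springer, Berlin, 1992.

\bibitem[BMS19]{BMS19}
F.~Bonsante, G.~Mondello, and J.-M. Schlenker.
\newblock Minimizing immersions of a hyperbolic surface in a hyperbolic
  3-manifold.
\newblock arXiv:1910.06557, 2019.

\bibitem[BST17]{BST17}
F.~Bonsante, A.~Seppi, and A.~Tamburelli.
\newblock On the volume of anti-de Sitter maximal globally hyperbolic
  three-manifolds.
\newblock arXiv:1703.01068, 2017.

\bibitem[Che73]{Che73}
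P.~R. Chernoff.
\newblock Essential self-adjointness of powers of generators of hyperbolic
  equations.
\newblock {\em J. Funct. Anal.}, 12:401--414, 1973.

\bibitem[Den25]{Den25}
J.~Deng.
\newblock Scalar curvature in dimension 4.
\newblock arXiv:2512.13528, 2025.

\bibitem[EG92]{EG92}
L.~C. Evans and R.~F. Gariepy.
\newblock {\em Measure theory and fine properties of functions}.
\newblock CRC Press, Boca Raton, FL, 1992.

\bibitem[GL83]{GL83}
M.~Gromov and H.~B. Lawson, Jr.
\newblock Positive scalar curvature and the Dirac operator on complete
  Riemannian manifolds.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 58:83--196, 1983.

\bibitem[Gro23]{Gro23}
M.~Gromov.
\newblock Four lectures on scalar curvature.
\newblock In {\em Perspectives in scalar curvature}, Vol.~1, pages 1--514.
  World Scientific, 2023.

\bibitem[KSX25]{KSX25}
D.~Kazaras, A.~Song, and K.~Xu.
\newblock Scalar curvature and volume entropy of hyperbolic 3-manifolds.
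\newblock {\em J. Eur. Math. Soc.}, 2025.

\bibitem[LeB96]{LeB96}
C.~LeBrun.
\newblock Four-manifolds without Einstein metrics.
\newblock {\em Math. Res. Lett.}, 3(2):133--147, 1996.

\bibitem[McC26]{McC26}
S.~McCormick.
\newblock Scalar curvature, volume comparison and renormalised volume.
\newblock arXiv:2612.12750, 2026.

\bibitem[Ope26a]{OAI26a}
OpenAI.
\newblock Positive scalar curvature forces rational inessentiality.
\newblock Preprint, \url{https://github.com/openai/math}, September 2026.

\bibitem[Ope26b]{OAI26b}
OpenAI.
\newblock An integral scalar curvature bound for real simplicial volume.
\newblock Preprint, \url{https://github.com/openai/math}, October 2026.

\bibitem[Per03]{Per03}
G.~Perelman.
\newblock Ricci flow with surgery on three-manifolds.
\newblock arXiv:math/0303109, 2003.

\bibitem[ROF92]{ROF92}
L.~I. Rudin, S.~Osher, and E.~Fatemi.
\newblock Nonlinear total variation based noise removal algorithms.
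\newblock {\em Physica D}, 60:259--268, 1992.

\bibitem[Sch89]{Sch89}
R.~M. Schoen.
\newblock Variational theory for the total scalar curvature functional for
  Riemannian metrics and related topics.
\newblock In {\em Topics in calculus of variations}, volume 1365 of {\em
  Lecture Notes in Math.}, pages 120--154. Springer, Berlin, 1989.

\bibitem[SY81]{SY81}
R.~Schoen and S.-T. Yau.
\newblock Proof of the positive mass theorem. II.
\newblock {\em Comm. Math. Phys.}, 79(2):231--260, 1981.

\bibitem[SY17]{SY17}
R.~Schoen and S.-T. Yau.
\newblock Positive scalar curvature and minimal hypersurface singularities.
\newblock arXiv:1704.05490, 2017.

\bibitem[TV95]{TV95}
S.~Trapani and G.~Valli.
\newblock One-harmonic maps on Riemann surfaces.
\newblock {\em Comm. Anal. Geom.}, 3:645--681, 1995.

\bibitem[Wit82]{Wit82}
E.~Witten.
\newblock Supersymmetry and Morse theory.
\newblock {\em J. Differential Geom.}, 17(4):661--692, 1982.

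\bibitem[WXY24]{WXY24}
J.~Wang, Z.~Xie, and G.~Yu.
\newblock A proof of Gromov's cube inequality on scalar curvature.
\newblock {\em J. Differential Geom.}, 128, 2024.

\bibitem[WZ26]{WZ26}
X.~Wang and B.~Zhu.
\newblock Volume entropy and scalar curvature near a hyperbolic metric.
\newblock arXiv:2610.06466, 2026.

\end{thebibliography}
\end{document}
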